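# Smooth limits of complete intersection curves of unbalanced degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peskine asked whether a smooth curve of $\mathbb P^3$ which is a flat limit of complete intersections of type $(a,b)$ is again a complete intersection. The answer is negative in positive characteristic. In characteristic zero it is known to be positive for $a\le 4$. We give a positive answer for every $a$ and all but finitely many $b$, namely for $b\ge \exp(a^c)$ with $c$ an absolute constant. In this range, the degree and the canonical bundle already force a smooth curve to be a complete intersection. Examples show that this stronger statement admits no bound polynomial in $a$.

## 1 Introduction

**The problem.**
We work over $\mathbb C$. The smooth complete intersections of two surfaces of degrees $a\le b$ form an open subset of the Hilbert scheme of smooth curves of $\mathbb P^3$. Peskine's question is whether this subset is also closed. The difficulty is that, in a one parameter family, the limits of the two equations may acquire a common factor while the limit curve stays smooth.

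**Motivations.**
A positive answer says that the smooth complete intersections fill a connected component of the Hilbert scheme of smooth curves. Through the Serre correspondence, the question is also tied to the existence of non split rank two bundles on $\mathbb P^3$ which are limits of split bundles. Finally, by taking linear sections, it governs the same question for subvarieties of codimension two in any $\mathbb P^n$.

**Known results and precise formulation.**
We say that the pair $(a,b)$ has *property (P)* if the following holds: whenever a flat family of curves in $\mathbb P^3$ has a complete intersection of type $(a,b)$ as its general member, every smooth member is such a complete intersection. Mohan Kumar [K] constructed counterexamples in positive characteristic. In characteristic zero, Ellia and Hartshorne [EH] proved (P) for $a\le4$. To our knowledge, no result covering every value of $a$ was available.

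We call a smooth connected curve $C\subset\mathbb P^3$ an *$(a,b)$-curve* if
$$\deg C=ab,\qquad \omega_C\simeq\mathcal O_C(a+b-4).$$
A smooth limit of complete intersections of type $(a,b)$ is an $(a,b)$-curve. One may thus ask, more strongly, for which pairs every $(a,b)$-curve is a complete intersection.

**The results.**

**Theorem 1.** *There is an absolute constant $c$ such that, for $a\ge2$ and $b\ge\exp(a^c)$, every $(a,b)$-curve is a complete intersection of type $(a,b)$.*

**Corollary 2.** *Let $a\ge 2$ and $b\ge\exp(a^c)$. A smooth subvariety of $\mathbb P^n$, $n\ge3$, which is a flat limit of complete intersections of type $(a,b)$ is such a complete intersection. In particular, for each $a$, property (P) can fail for at most finitely many $b$.*

**Proposition 3.** *For infinitely many $a$, there is an $(a,b)$-curve with $b\ge a^{\sqrt a/22}$ which is not a complete intersection.*

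So the bound of Theorem 1 has the right shape, up to the value of $c$. These results do not settle Peskine's question completely: the pairs with $a\ge5$ and $a\le b<\exp(a^c)$ are not decided here. We do not claim that the curves of Proposition 3 are limits of complete intersections.

**The methods.**
An $(a,b)$-curve $C$ which is not a complete intersection lies on a surface of degree $s=a-k$ with $k\ge1$. For large $b$, the trivialization of $\omega_C(4-a-b)$ lifts to the normalization of this surface and defines an effective divisor. We correct the hyperplane class along the components of this divisor which miss $C$, as in the Zariski decomposition [Z]. This gives a nef class of square $s+\rho$, with $\rho$ rational.

An exact identity then shows that $k-\rho$ is strictly positive and of order $1/b$. On the other hand, the denominator of $\rho$ is bounded in terms of $a$ alone. This bounds $b$.

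The general plan of bounding smooth subvarieties through a hypersurface of fixed degree containing them goes back to Ellingsrud and Peskine [EP].

## 2 The surface containing an $(a,b)$-curve

### 2.1 Reduction to a surface of degree less than $a$

The following argument is classical.

**Lemma 4.** *Let $b>a$ and let $C$ be an $(a,b)$-curve which is not a complete intersection of type $(a,b)$. Then $C$ lies on an integral surface of degree $s<a$.*

*Proof.* The Serre correspondence [H] gives a rank two bundle $E$ on $\mathbb P^3$ with $c_1=a+b$, $c_2=ab$, and an exact sequence
$$0\to\mathcal O\to E\to\mathcal I_C(a+b)\to0 .$$
A semistable rank two bundle satisfies $c_1^2\le 4c_2$ (the Schwarzenberger–Bogomolov inequality). Here $c_1^2-4c_2=(b-a)^2>0$. Hence the largest integer $m$ with $H^0(E(-m))\ne0$ satisfies $m>(a+b)/2$.

By maximality, a nonzero section of $E(-m)$ vanishes nowhere or along a curve. The degree of its zero scheme is $c_2(E(-m))=(m-a)(m-b)$, so $m\ge b$.

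If $m=b$, the section vanishes nowhere. Then $E\simeq\mathcal O(a)\oplus\mathcal O(b)$ and $C$ is a complete intersection, which is excluded. Thus $m>b$, and the exact sequence gives a surface of degree $a+b-m<a$ through $C$. As $C$ is integral, it lies on a reduced component of this surface. ∎

### 2.2 Notation

Let $S\subset\mathbb P^3$ be an integral surface of degree $s<a$. We denote by $X$ its normalization and by $H$ the hyperplane class on $X$. The degree of a curve on $X$ is its intersection number with $H$. We have
$$K_X\sim(s-4)H-\Delta, \tag{1}$$
where the conductor $\Delta$ is an effective Weil divisor lying over the singular locus of $S$.

Projection from a point outside $S$ gives a finite map $\pi:X\to\mathbb P^2$ of degree $s$. Its ramification divisor is linearly equivalent to $K_X+3H$. Consequently
$$(s-1)H-\Delta\ \text{ is linearly equivalent to an effective divisor.}\tag{2}$$
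In particular $\deg\Delta\le s(s-1)$.

We use Mumford's intersection theory on normal surfaces [M1]. Given a resolution $\mu:\tilde X\to X$, the pull-back of a Weil divisor is its strict transform plus the unique rational combination of exceptional curves which makes it orthogonal to all exceptional curves. Intersection numbers are those of the pull-backs. The Hodge index theorem holds. Two distinct integral curves have a nonnegative intersection number, which is positive exactly when they meet.

**Lemma 5.** *An integral curve $\Gamma\subset X$ not contained in $\Delta$ satisfies $\Gamma^2\ge-s\deg\Gamma$.*

*Proof.* On the minimal resolution, both $\mu^*K_X-K_{\tilde X}$ and $\mu^*\Gamma-\tilde\Gamma$ are effective and exceptional. So
$$(K_X+\Gamma)\cdot\Gamma\ge(K_{\tilde X}+\tilde\Gamma)\cdot\tilde\Gamma\ge-2.$$
By (1), $K_X\cdot\Gamma\le(s-4)\deg\Gamma$, and the inequality follows. ∎

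### 2.3 Bounds depending only on $a$

**Lemma 6.** *$H^1(X,\omega_X(-m))=0$ for $m\ge a^3$.*

*Proof.* The surface $X$ is Cohen–Macaulay. By duality it suffices to show that $h(m):=h^1(\mathcal O_X(m))$ vanishes. This is clear if $s=1$, so let $s\ge2$. We follow Mumford's regularity argument [M2].

The pull-back $\Lambda\subset X$ of a general plane is a smooth connected curve of degree $s$ and genus $\gamma\le(s-1)(s-2)/2$. Thus $h^1(\mathcal O_\Lambda(m))\le\gamma$ for $m\ge0$, and $h^1(\mathcal O_\Lambda(m))=0$ for $m\ge s-2$. Mumford's vanishing theorem for ample line bundles on normal surfaces [M3] gives $h(-1)=0$. The restriction sequences then give $h(m)\le s\gamma$ for all $m\ge0$.

For $m\ge s-1$ we have $h(m)\le h(m-1)$, with equality if and only if the restriction $H^0(\mathcal O_X(m))\to H^0(\mathcal O_\Lambda(m))$ is onto. Since $\mathcal O_\Lambda$ is $(s-1)$-regular, this surjectivity then persists in all higher degrees. In that case $h$ is constant from $m-1$ on, hence zero by Serre's vanishing theorem.

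So $h$ decreases strictly until it vanishes, and $h(m)=0$ for $m\ge s-1+s\gamma$. This number is at most $a^3$. ∎

**Lemma 7.** *There is an absolute constant $c_1$ with the following property. Put $t=a^{c_1}$, and let $\Theta\subset X$ be a reduced curve, possibly empty, of degree at most $a^2$. Then there is a resolution $\tilde X\to X$ on which the exceptional curves and the strict transforms of the components of $\Theta$ are at most $t$ in number, and each of these curves $G$ satisfies*
$$|G^2|\le t,\qquad |K_{\tilde X}\cdot G|\le t.$$

*Proof.* We use Jung's method ([BHPV], III.5–6). In this proof, "bounded" means bounded in absolute value by a fixed power of $a$.

The branch locus of $\pi$ lies in the discriminant curve, of degree $s(s-1)$. So there is a reduced plane curve $B$ of degree $d\le2a^2$ containing the branch locus and $\pi(\Theta)$.

Blow up the singular points of the successive strict transforms of $B$. Their multiplicities $m_i\ge 2$ satisfy $\sum m_i(m_i-1)\le d(d-1)$. After at most $d^2$ blow-ups the strict transform is smooth, and it meets the reduced exceptional divisor with total multiplicity at most $\sum m_i\le d^2$. At most $d^2$ further blow-ups give a surface $W$ on which the reduced total transform $B_W$ has simple normal crossings. The number of components and of crossing points of $B_W$ is bounded, and so are the genera and self-intersections of the components.

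Let $V$ be the normalization of $W$ in $\mathbb C(X)$. It maps birationally onto $X$. The map $V\to W$ is finite of degree $s$ and étale outside $B_W$. Analytically locally, it is therefore a toric cover defined by a sublattice of $\mathbb Z^2$ of index at most $s$. This has two consequences.

- The singular points of $V$ lie over crossing points of $B_W$ and are cyclic quotient singularities of order at most $s$. Each is resolved by a chain of at most $s$ rational curves, with self-intersections between $-s$ and $-2$.
- The curves $G'\subset V$ lying over a component $B'$ of $B_W$ are smooth and pairwise disjoint. Each map $G'\to B'$ is branched only over crossing points, so the genus of $G'$ is bounded. By the projection formula, $G'^2=(f/r)B'^2$, where $f\le s$ is the degree of $G'\to B'$ and $r\ge1$ is the ramification index along $G'$.

Let $\tilde X$ be the minimal resolution of $V$. Passing to the strict transform lowers $G'^2$ by less than $1$ for each singular point on $G'$. Hence the curves of $\tilde X$ lying over $B$ are bounded in number, genus and self-intersection. By adjunction their canonical degrees are bounded too. They include all the curves of the statement. ∎

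From now on we put $Q=t^t$. Suppose that some of the curves of Lemma 7 have a negative definite intersection matrix $-A$. Hadamard's inequality bounds every principal minor of $A$ by $Q$. Since $\det A$ is a positive integer and $A^{-1}$ is positive definite, we get
$$1\le\det A\le Q,\qquad |(A^{-1})_{ij}|\le Q\quad\text{for all } i,j.\tag{3}$$

## 3 A necessary condition on an $(a,b)$-curve

### 3.1 Statement of the condition

In this section $b\ge a^3+4$, and $C$ is an $(a,b)$-curve lying on an integral surface $S$ of degree $s<a$. We put
$$k=a-s\ge1,\qquad e=a+b-4,\qquad N=b+k.$$
The degree of $C$ exceeds that of the singular curve of $S$. The strict transform of $C$ on $X$ is finite and birational over the smooth curve $C$, so it is isomorphic to $C$. We still denote it by $C$. It is not a component of $\Delta$.

**Lemma 8.** *There is an effective Weil divisor $Z$ on $X$, not containing $C$, such that $Z\sim K_X+C-eH$. Equivalently,*
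$$C\sim NH+\Delta+Z.\tag{4}$$

*Proof.* Apply $\mathcal Hom(-,\omega_X)$ to the ideal sequence of $C$ in $X$, and twist. We obtain
$$0\to\omega_X(-e)\to\omega_X(C)(-e)\to\omega_C(-e)\simeq\mathcal O_C\to0,$$
where $\omega_X(C)$ is the reflexive sheaf attached to $K_X+C$. By Lemma 6, the section $1$ of $\mathcal O_C$ lifts. The divisor $Z$ of a lift does not contain $C$. Formula (4) follows from (1). ∎

Write $Z=Z_0+Z_1$, where $Z_0$ collects the components disjoint from $C$ and $Z_1$ those which meet $C$. By (4), $C^2\ge Nab>0$. The Hodge index theorem shows that the intersection form is negative definite on the span of the numerical classes of the components of $Z_0$.

These classes are linearly independent. Indeed, a relation would make two nonzero effective divisors without common component numerically equivalent. Their common class would be nonzero, orthogonal to $C$, and of nonnegative square.

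There is therefore a unique $\mathbb Q$-divisor $D$ supported on $Z_0$ such that
$$P:=H+D\quad\text{satisfies}\quad P\cdot\Gamma=0\ \text{ for every component }\Gamma\text{ of }Z_0.$$
The divisor $D$ is effective. To see this, write $D=D_+-D_-$ with $D_\pm$ effective and without common component. If $D_-\neq0$, then $P\cdot D_-\ge H\cdot D_--D_-^2>0$, which is absurd.

It follows that $P$ is nef. We put $\rho=H\cdot D\ge0$, so that $H\cdot P=s+\rho$.

**Proposition 9.** *We have*
$$N(k-\rho)=ak+(\Delta+Z_1)\cdot P.\tag{5}$$
*In particular $\rho<k$.*

*Proof.* The curve $C$ misses the support of $D$, so $C\cdot P=C\cdot H=ab$. Intersect (4) with $P$ and use $Z_0\cdot P=0$:
$$ab=N(s+\rho)+(\Delta+Z_1)\cdot P.$$
On the other hand $ab=a(N-k)=N(s+k)-ak$. This gives (5). The right hand side of (5) is positive because $k\ge1$ and $P$ is nef. ∎

### 3.2 Proof of Theorem 1

We bound $k-\rho$ from below and the right hand side of (5) from above, both independently of $b$.

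#### 3.2.1 The components which miss the curve

**Lemma 10.** *$k-\rho\ge1/Q$.*

*Proof.* Let $\Gamma$ be a component of $Z_0$ not contained in $\Delta$, and let $d_\Gamma$ be its coefficient in $D$. By Lemma 5,
$$0=P\cdot\Gamma\ge\deg\Gamma+d_\Gamma\Gamma^2\ge(1-s\,d_\Gamma)\deg\Gamma .$$
So $d_\Gamma\ge1/s$. The total degree of these components is thus at most $s\rho<sk$. Adding the components contained in $\Delta$, the support $\Theta$ of $Z_0$ has degree at most $sk+s(s-1)\le a^2$.

Take the resolution given by Lemma 7 for this $\Theta$. Let $G_1,\dots,G_n$ be the exceptional curves together with the strict transforms of the components of $\Theta$. Their intersection matrix $-A$ is negative definite, because their span is the orthogonal sum of the span of the exceptional curves and the pull-back of the span of the components of $\Theta$.

The divisor $\mu^*P-\mu^*H$ is a combination of the $G_i$, and $\mu^*P$ is orthogonal to each $G_i$. Let $v$ be the integer vector $(\mu^*H\cdot G_i)_i$. We find
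$$\rho=v^{\mathsf T}A^{-1}v\in\frac1{\det A}\,\mathbb Z.$$
Since $k$ is an integer and $k-\rho>0$, the lemma follows from (3). ∎

#### 3.2.2 The components which meet the curve

Put $\delta=t^2(t+1)Q$.

**Lemma 11.** *Let $\Gamma$ be a component of $Z_1$, with coefficient $z$. Then $C\cdot\Gamma\le\delta$ and $z\le Q\delta$.*

*Proof.* Take the resolution given by Lemma 7 for $\Theta=\emptyset$. Let $E_i$ be its exceptional curves and $-A$ their intersection matrix. The strict transform $\tilde C$ is isomorphic to $C$.

We first check that $0\le\tilde C\cdot E_i\le1$. Suppose that $E_i$ lies over a point $p\in C$. Choose a local function on $X$ at $p$ which restricts to a uniformizing parameter of $C$. Its pull-back vanishes on $E_i$, and vanishes to order one on $\tilde C$. This proves the inequality.

Now write $\mu^*(K_X+C)=K_{\tilde X}+\tilde C+\sum x_iE_i$. The vector $x$ is the image under $A^{-1}$ of the vector $\big((K_{\tilde X}+\tilde C)\cdot E_i\big)_i$. By (3), $|x_i|\le t(t+1)Q$. Adjunction gives $(K_{\tilde X}+\tilde C)\cdot\tilde C=\deg\omega_C=eH\cdot C$. Therefore
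$$Z\cdot C=(K_X+C-eH)\cdot C=\sum x_i\,(E_i\cdot\tilde C)\le\delta .$$

Every component of $Z$ contributes nonnegatively to $Z\cdot C$, so $z\,(C\cdot\Gamma)\le\delta$. Finally $z\ge1$, and $C\cdot\Gamma$ is a positive element of $\frac1{\det A}\mathbb Z$, hence at least $1/Q$. Both inequalities follow. ∎

#### 3.2.3 End of the proof

Let $C$ be an $(a,b)$-curve which is not a complete intersection of type $(a,b)$, with $b\ge a^3+4$. By Lemma 4, the setting of section 3.1 applies. There are two cases.

Suppose first that some component $\Gamma$ of $Z_1$ is not contained in $\Delta$, and let $z$ be its coefficient. By (4) and Lemmas 5 and 11,
$$\delta\ge C\cdot\Gamma\ge N\deg\Gamma+z\Gamma^2\ge(N-sQ\delta)\deg\Gamma .$$
Hence $N\le\delta+aQ\delta$.

Suppose now that every component of $Z_1$ is contained in $\Delta$. Then $Z_1\le Q\delta\,\Delta$ by Lemma 11. As $P$ is nef and $s+\rho<a$, statement (2) gives
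$$\Delta\cdot P\le(s-1)(s+\rho)\le a^2.$$
Formula (5) and Lemma 10 yield $N\le Q\,a^2(Q\delta+2)$.

Recall that $t=a^{c_1}$, $Q=t^t$ and $\delta=t^2(t+1)Q$. In both cases $b<N\le\exp(a^c)$ for a suitable absolute constant $c$. We choose $c$ large enough that $\exp(a^c)\ge a^3+4$ as well, and Theorem 1 follows. ∎

## 4 Application to limits and comparison with known results

*Proof of Corollary 2.* Let $Y_0\subset\mathbb P^n$ be smooth and the flat limit of complete intersections $Y_\lambda$ of type $(a,b)$. We may assume that the family is smooth, over a smooth curve.

Let $n=3$. The curve $Y_0$ has degree $ab$, and it is connected by Zariski's connectedness theorem. The line bundle $\omega_{Y_0}(4-a-b)$ has degree zero, and it has a nonzero section by semicontinuity. It is therefore trivial. So $Y_0$ is an $(a,b)$-curve and Theorem 1 applies.

Let $n>3$. Cutting the family with a general $\mathbb P^3$, we find that a general curve section of $Y_0$ is a complete intersection of type $(a,b)$. A smooth connected variety whose general curve section is arithmetically Cohen–Macaulay is itself arithmetically Cohen–Macaulay, with the same graded Betti numbers. Thus $Y_0$ is a complete intersection of type $(a,b)$. ∎

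For $a\le4$, the theorem of [EH] is stronger than Corollary 2, since it has no restriction on $b$. Corollary 2 applies to every $a$, and it requires no assumption on the singularities of the surfaces containing the limit.

Theorem 1 may also be compared with Gherardelli's theorem [G], which says that a subcanonical and projectively normal space curve is a complete intersection. Here projective normality is replaced by a condition on the degree and the twist only.

## 5 Examples

**Lemma 12.** *Let $S$ be a smooth surface of degree $s$ containing pairwise disjoint smooth complete intersection curves $\Gamma_i$ of types $(\alpha_i,\beta_i)$. Put $p_i=s-\alpha_i-\beta_i$, and assume $p_i>\max(0,\alpha_i+\beta_i-4)$. Let $q$ be the least common multiple of the $p_i$, and assume that*
$$\rho:=\sum_i\frac{\alpha_i\beta_i}{p_i}=k-\frac1q$$
*for an integer $k\ge 1$. Put $a=s+k$ and $b=k(aq-1)$. If $b\ge a$, then $S$ contains an $(a,b)$-curve which is not a complete intersection.*

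*Proof.* Put $N=kaq$, $Y=\sum(N/p_i)\Gamma_i$ and $L=\mathcal O_S(NH+Y)$. Adjunction gives $\mathcal O_{\Gamma_i}(\Gamma_i)=\mathcal O_{\Gamma_i}(-p_i)$, so $L$ is trivial on each $\Gamma_i$.

The obstructions to extending a trivialization from $\Gamma_i$ to $Y$ lie in the groups $H^1(\mathcal O_{\Gamma_i}(jp_i))$, $j\ge1$. These vanish because $p_i>\alpha_i+\beta_i-4$. The trivialization then extends to $S$, since $H^1(\mathcal O_S(N))=0$.

Hence $|L|$ has no base point. As $L$ is big, a general member $C$ is smooth, connected and disjoint from $Y$. We compute
$$\omega_C=\mathcal O_C(N+s-4)=\mathcal O_C(a+b-4),\qquad \deg C=N(s+\rho)=Na-ka=ab.$$
The degree and the canonical twist determine the type of a complete intersection. So if $C$ were one, it would be of type $(a,b)$, and could not lie on a surface of degree $s<a$. ∎

For instance, a line on a smooth quartic gives $\rho=1/2$, $k=1$, $q=2$, and thus a $(5,9)$-curve which is not a complete intersection.

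*Proof of Proposition 3.* Fix $\ell\ge1$ and put $s=100\ell^2$. For each integer $h$ with $10\ell<h\le11\ell$, let $p_h=s-2h\ge78\ell^2$. Let $q$ be the least common multiple of these $\ell$ numbers.

The integers $q/p_h$ have no common factor. So there are integers $n_h$ with
$$\sum_h \frac{n_h}{p_h}\equiv-\frac1q \pmod{\mathbb Z}.$$
By Lagrange's theorem, the least nonnegative residue of $4h^2-n_h$ modulo $p_h$ is a sum of four squares $u_{h,1}^2+\dots+u_{h,4}^2$. We may take $0\le u_{h,j}<h$, because $p_h<h^2$.

Choose $4\ell$ pairwise disjoint smooth complete intersection curves of types $(h-u_{h,j},\,h+u_{h,j})$. The ideal sheaf of their union is the product of their ideal sheaves, so it is globally generated in degree $4\ell\cdot22\ell<s$. By Bertini's theorem, a general surface of degree $s$ through them is smooth away from the curves. It is smooth along them too, since a general section of a globally generated rank two bundle on a curve vanishes nowhere.

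For each $h$ we have $p_h>2h-4$ and $\sum_j(h^2-u_{h,j}^2)\equiv n_h \pmod{p_h}$. Hence $\rho=k-1/q$ for an integer $k\ge1$. Moreover $\rho\le4\ell\cdot121/78$, so $k\le7\ell$ and
$$100\ell^2<a\le107\ell^2 .$$

It remains to estimate $q$. Let $p$ be the smallest of the $p_h$. The identity
$$\sum_{j=0}^{\ell-1}(-1)^j\binom{\ell-1}{j}\frac1{p+2j}=\frac{2^{\ell-1}(\ell-1)!}{\prod_h p_h}$$
shows that $q$ times the right hand side is a positive integer. Therefore
$$q\ge\frac{(78\ell^2)^\ell}{(2\ell)^\ell}=(39\ell)^\ell\ge a^{\ell/2}\ge a^{\sqrt a/22}.$$
Since $b=k(aq-1)\ge\max(a,q)$, Lemma 12 gives the required curve. ∎
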